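\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Noncollision singularities for all masses]{Noncollision Singularities for All Masses in the Planar Newtonian $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solution of the $N$-body problem can become unbounded in finite time without any collision. The known examples require specially chosen masses. We prove that such solutions exist in the plane for every $N\ge4$ and all positive masses. For $N=4$ this answers a question of Xue. In our solutions a tight binary shuttles between two other bodies, passing ever closer to triple collision. Each passage uses the mechanism by which Moeckel and Montgomery realized syzygy sequences: a little angular momentum spins the collapsing triple through a full turn and joins a collision orbit to an ejection orbit. The spiraling at the Euler restpoints lets us aim the ejected binary and avoid double collisions.
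\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a theorem of Painlev\'e. A solution $Q=(q_1,\dots,q_N)$ of Newton's equations
\[
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad q_i\in\C,
\]
has a {\it singularity} if its maximal interval of existence ends at a finite time. If the positions converge at that time, the singularity is a collision. Otherwise it is a {\it noncollision singularity}. Painlev\'e \cite{Painleve} proved that three bodies have no noncollision singularities, and conjectured that four or more bodies do.

The conjecture is now a theorem, but the masses in the known examples are chosen to suit the construction. When he settled the four-body case, Xue \cite[Question 2]{Xue} asked whether noncollision singularities occur for every choice of four positive masses. They do, and the same holds for any larger number of bodies.

\begin{theorem}\label{th1}
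For every $N\ge4$ and all positive masses $m_1,\dots,m_N$, the planar Newtonian $N$-body problem has a solution with a noncollision singularity.
\end{theorem}

Planar solutions are also spatial solutions, so the theorem holds in every dimension greater than one. The proof uses no numerical computation.

{\bf The shuttle.}
Choose four of the bodies and label them so that
\begin{equation}\label{masses}
\max(m_2,m_3)\le\min(m_1,m_4).
\end{equation}
Bodies 2 and 3 form the {\it binary} $B$, of mass $m_B=m_2+m_3$. It will travel back and forth between the {\it outer bodies} 1 and 4. Any further bodies are {\it spectators}. A {\it regularized solution} may have collisions between 2 and 3, through which it is continued by Levi-Civita's method, but no other collisions.

{\bf Admissible collisions.}
An {\it Euler collision solution} is a regularized solution on $[0,t_*)$, not in collision at $t=0$, which ends as follows. One of the triples $123$ or $432$ collides at time $t_*$, approaching Euler's collinear central configuration in the listed order, while the other bodies stay apart from the triple and from each other. More precisely, the blown-up orbit converges to one of the restpoints of Section \ref{s_triple}.

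The {\it axis} of the collision is the limiting direction from the colliding outer body to the binary. The other outer body is the {\it target}, and its distance $D$ from the collision point is the {\it range}. We call the solution {\it admissible} if
\begin{itemize}
\item[(A1)] the axis makes an angle less than $\delta_0$ with the direction to the target;
\item[(A2)] at time $t_*$ no spectator lies on the line through the collision point and the target;
\item[(A3)] all of its binary collisions are {\it clean}.
\end{itemize}
The constant $\delta_0>0$ depends only on the masses and is fixed in Section \ref{s_spin}. Cleanness is a nondegeneracy condition defined in Section \ref{s_binary}. Admissible solutions exist. Indeed, the axis and the final positions can be prescribed freely, and a solution started shortly before $t_*$ has no binary collisions.

Theorem \ref{th1} follows from the next result, which trades one triple collision for a later one with a larger range. Put $\eta=m_B/(2\max(m_1,m_4))$.

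\begin{theorem}\label{th2}
Let $Q$ be admissible, with collision time $t_*$ and range $D$, and let $\epsilon>0$. Then there is an admissible solution $\tilde Q$, ending in a collision of the other triple, such that
\begin{itemize}
\item[(a)] its initial condition and collision time are within $\epsilon$ of those of $Q$;
\item[(b)] its range exceeds $(1+\eta)D$;
\item[(c)] it has no collision of any kind on some interval $[0,t_1]$, and at time $t_1$ the configuration has diameter greater than $D/2$.
\end{itemize}
\end{theorem}

{\sc Proof of Theorem \ref{th1} from Theorem \ref{th2}.}
Start from an admissible $Q_0$ of range $D$ and a closed ball $\mathcal B_0$ centered at its initial condition. Given $Q_{n-1}$ and $\mathcal B_{n-1}$, apply Theorem \ref{th2} with $\epsilon<2^{-n}$ so small that the new solution $Q_n$ starts in the interior of $\mathcal B_{n-1}$. Let $t_n$ be the time given by (c). Property (c) is open. So there is a closed ball $\mathcal B_n\subset\mathcal B_{n-1}$, centered at the initial condition of $Q_n$, all of whose solutions are collision-free on $[0,t_n]$ and have diameter greater than $(1+\eta)^{n-1}D/2$ at time $t_n$. By (a) the $t_n$ are bounded. A solution starting in $\bigcap\mathcal B_n$ is therefore collision-free and unbounded on the finite interval $[0,\sup t_n)$. QED
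\vskip .3cm

The proof shows that every admissible solution is a limit of solutions with noncollision singularities. For $N=4$ this includes the collinear solutions, ordered $1,2,3,4$, whose first collision is an Euler collision.

{\bf A history of special masses.}
Mather and McGehee \cite{MaMc} used repeated approaches to triple collision to send four bodies on a line to infinity in finite time. Their solutions have infinitely many binary collisions. The first true noncollision singularities are due to Xia \cite{Xia}, for five bodies in space, and Gerver \cite{Gerver}, for a large number of bodies in the plane. Both constructions use symmetries which force some of the masses to be equal. Xue \cite{Xue} treated four bodies in the plane, two of them very light.

Gerver, Huang and Xue \cite{GHX} reached comparable masses with a binary shuttling between two outer bodies, and we adopt their arrangement. Their solutions are nearly isosceles and pass near equilateral triple collisions. The two masses of their binary are equal, the outer masses lie in a residual subset of a certain open set, and a transversality condition is checked numerically. They note that their model allows four equal masses.

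There are two obstacles to treating all masses. The fate of an orbit which just misses triple collision depends on the masses, so the right pair need not come out as a binary, or go in the right direction. Moreover, the transversality needed to link one encounter to the next concerns orbits which are not known explicitly.

{\bf The main idea behind the proof of Theorem \ref{th2}.}
We borrow the mechanism of Moeckel \cite{Moeckel} and of Moeckel and Montgomery \cite{MoMo}. As their eccentricity tends to one, the homographic solutions converge to a cycle of restpoint connections. One connection lies at size zero. It describes an infinitesimal triple spinning through $360^\circ$, and it leads from a collision restpoint to an ejection restpoint. With a little angular momentum one can therefore follow a collision orbit in and a freely chosen ejection orbit out.

In \cite{MoMo} the spinning triangle is equilateral. We spin the collinear configuration, and we leave along the zero energy collinear ejection orbit on which 2 and 3 form a binary. This orbit exists for all masses. By following it at a very small scale we send the binary toward the target as fast as we like.

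The second ingredient of \cite{MoMo} is the spiraling at the Euler restpoints, which there produces repeated syzygies. Here it has two other uses. First, it forces the nearby spinning orbits to turn through slightly {\it less} than $360^\circ$, and this deficit lets us aim. Second, the perturbation of the incoming solution rotates as the passage gets deeper. We can thus choose its direction so as to destroy all earlier binary collisions.

The transversality that we need along the spinning orbit follows from an explicit solution of the variational equation. The next triple collision is then found by a degree argument.

\section{Proof of Theorem \ref{th2}}

Sections \ref{s_triple}--\ref{s_binary} prepare the pieces. They are written for the triple $123$ and apply to $432$ after relabeling. Section \ref{s_aim} constructs $\tilde Q$, and Section \ref{s_clean} arranges (A3).

We use the standard theory of normally hyperbolic manifolds of restpoints \cite{HPS}, and two classical facts about three bodies. A solution continued through binary collisions exists for all time unless it reaches triple collision \cite{SM}. On McGehee's regularized collinear collision manifold, the radial velocity $v$ defined below is a proper function, the flow is gradient-like with respect to $v$, and the only restpoints are the two Euler restpoints \cite{McGehee}.

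\subsection{Triple collision}\label{s_triple}

Give the space $\C^2$ of centered configurations of the triple its mass metric. Let $e_1$ be the real unit Euler configuration with $q_1<q_2<q_3$, and let $e_2$ be a real unit vector orthogonal to it. Write the configuration as
\[
re^{i\theta}\,\frac{e_1+\xi e_2}{\sqrt{1+|\xi|^2}},\qquad \xi=x+iy,
\]
and the potential energy as $-U(\xi)/r$. Let $h$ and $\omega$ be the internal energy and angular momentum of the triple. McGehee's variables are
\[
v=r^{1/2}\dot r,\qquad \varpi=r^{-1/2}\omega,\qquad w=r^{3/2}\dot\xi,\qquad dt=r^{3/2}d\tau .
\]
An isolated triple obeys
\begin{equation}\label{blowup}
\begin{gathered}
r'=vr,\qquad v'=\tfrac12v^2+\varpi^2+\|w\|^2-U,\qquad \varpi'=-\tfrac12v\varpi,\\
\theta'=\varpi-\frac{\im(\bar\xi w)}{1+|\xi|^2},\qquad \xi'=w,\qquad
D_\tau w=\nabla U-(\tfrac12v+2i\varpi)w,\\
\tfrac12(v^2+\varpi^2+\|w\|^2)-U=rh .
\end{gathered}
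\end{equation}
The gradient and covariant derivative refer to the metric $\|w\|=|w|/(1+|\xi|^2)$.

The next lemma gives the spiraling. For the known range of spiraling masses see \cite{MMS}. We include a proof of the case we need.

\begin{lemma}\label{l_spiral}
We have $U=U_0\bigl(1+\frac12(3+2b)x^2-\frac12by^2\bigr)+O(|\xi|^3)$, and \eqref{masses} implies $b>1/8$.
\end{lemma}

\begin{proof}
At the Euler configuration consider the operator $(\mathsf Ay)_i=\sum_{j\ne i}m_j(y_i-y_j)/r_{ij}^3$. It has eigenvectors $e_1,e_2$, with eigenvalues which we call $\lambda_0$ and $\lambda_0(1+b)$. The Hessian of $\sum m_im_j/r_{ij}$ is $2\mathsf A$ along the line and $-\mathsf A$ across it. This gives the expansion.

Rescale so that $r_{13}=1$. The central configuration equations read
\[
\frac{m_2+m_3}{r_{23}^3}=\lambda_0+m_1\frac{1+r_{12}}{r_{12}^2},\qquad
\frac{m_1+m_2}{r_{12}^3}=\lambda_0+m_3\frac{1+r_{23}}{r_{23}^2}.
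\]
Eliminating $\lambda_0$ and using $m_3\le m_1$ gives $r_{12}\ge r_{23}$, so $r_{12}\ge\frac12$. Now $\mathsf A$ is a sum of three nonnegative operators, one for each pair, with nonzero eigenvalues $(m_i+m_j)/r_{ij}^3$. So the first equation gives $\lambda_0b\ge m_1(1+r_{12})/r_{12}^2$. The second gives $\lambda_0<2m_1/r_{12}^3$. Hence $b>\frac12r_{12}(1+r_{12})\ge\frac38$.
\end{proof}

Now restore the other bodies. Let $Y$ list their positions and velocities, together with those of the center of mass of the triple. Put $\rho=\sqrt r$ and $c=(\theta,h,t,Y)$. The equations are analytic in $\rho$. Those for $v,\varpi,w$ acquire terms $O(\rho^6)$, and $(h,t,Y)'=O(\rho^3)$.

The Euler {\it ejection restpoints} are given by $\rho=\xi=w=\varpi=0$ and $v=v_0=\sqrt{2U_0}$, with $c$ arbitrary. Near them we eliminate $v$ by the energy relation and use the time $T$ with $dT=v\,d\tau$. Thus $T=\log r+\text{const}$ when $r>0$. The linearized equations include
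\[
\rho_T=\tfrac12\rho,\quad \varpi_T=-\tfrac12\varpi,\quad
x_{TT}+\tfrac12x_T=\tfrac12(3+2b)x,\quad y_{TT}+\tfrac12y_T=-\tfrac12by .
\]
Define $\kappa$, $\nu>2$, $\beta>0$ and $\gamma$ by
\[
\kappa=6+4b=\nu(\nu+1),\qquad \beta^2=\tfrac b2-\tfrac1{16},\qquad \gamma=-\tfrac14+i\beta .
\]
The $x$-equation has real eigencoordinates $s,u$, with eigenvalues $\nu/2$ and $-(1+\nu)/2$. We choose the sign of $s$ so that moving in the positive $s$-direction brings 2 and 3 closer together. The $y$-equation has a complex eigencoordinate $z$ with eigenvalue $\gamma$. Put $n=(z,\varpi,u)$.

The unstable manifolds of the restpoints fill an analytic manifold $W$ of codimension four, which is a graph over $(\rho,s,c)$. Subtracting the graph function from $n$, we may assume $W=\{n=0\}$. With $\varepsilon=\rho+|s|+|n|$ the equations become
\begin{equation}\label{local}
n_T=\bigl(\operatorname{diag}(\gamma,-\tfrac12,-\tfrac{1+\nu}2)+O(\varepsilon)\bigr)n,\qquad
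s_T=\tfrac\nu2s+O(\varepsilon^2),\qquad c_T=O(\varepsilon).
\end{equation}
On $W$ we can also use the coordinates $\rho$, $s$ and $c_*=(\theta_*,h_*,t_*,Y_*)$, where $c_*$ is the limit of $c$ as $T\to-\infty$. Reversing time gives the same description near the {\it collision restpoints}, where $v=-v_0$. We use the same letters there. The axis of a collision is $e^{i\theta_*}$, and we call $(h_*,t_*,Y_*)$ its {\it data}.

For an isolated triple, $W$ consists of collinear motions, since these already account for both unstable directions. Suppose instead that the other bodies have bounded velocities, and that their distances from the triple and from each other are of order $k\gg1$. If we divide the positions in $Y$ by $k$, the equations become analytic in $1/k$, and the triple is isolated at $1/k=0$. Consequently:
\begin{itemize}
\item[(F)] At a point of $W$ with $r$ of order one, the state of the triple is within $O(1/k)$ of the collinear state with the same $r,s,\theta_*,h_*$.
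\end{itemize}
By scaling, the local description applies here whenever $s$, $rh$ and $r/k$ are small.

We need to know how $n$ is carried past the restpoints. Along an orbit in the stable manifold, starting at a point $o$ when $T=0$, put
\[
z_\infty(o)=\lim_{T\to\infty}e^{-\gamma T}z(T).
\]
Along an orbit in $W$ which reaches a point $o'$ when $T=0$, the variation $\delta n$ obeys a closed linear equation. For $\zeta\in\C$ it has exactly one solution of the form $(e^{\gamma T}\zeta,0,0)+o(e^{-T/4})$ as $T\to-\infty$. Call its value at $T=0$ $\Phi_{o'}(\zeta)$. Both definitions make sense because $\varepsilon$ decays exponentially and $\gamma$ is the weakest stable eigenvalue. The map $\Phi_{o'}$ is real linear and injective.

\begin{lemma}\label{l_corner}
Fix a small neighborhood of a compact set of ejection restpoints. Consider a sequence of orbit segments in it, with $0\le T\le\ell$ and $\ell\to\infty$, whose endpoints converge to $o$ and $o'$. Then $o$ and $o'$ lie in the stable and unstable manifolds of the same restpoint, and
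\[
n(\ell)=\Phi_{o'}\bigl(e^{\gamma\ell}z_\infty(o)\bigr)+o(e^{-\ell/4}).
\]
\end{lemma}

\begin{proof}
Integrate the equation for $n$ forward and those for $\rho,s$ backward. This gives $\varepsilon\le C(e^{-T/5}+e^{-(\ell-T)/2})$. So $\int_M^{\ell-M}\varepsilon\,dT=O(e^{-M/5})$, uniformly in $\ell$, and the first claim follows.

By Gronwall's inequality $e^{T/4}n$ is uniformly bounded. Hence $e^{-\gamma T}z$ changes by $O(e^{-M/5})$ on $[M,\ell-M]$. By variation of constants, $e^{T/4}(\varpi,u)$ is $O(e^{-M/5})+o(1)$ at $T=\ell-M$. On the two end intervals of length $M$, the coefficient matrix in \eqref{local} converges to the one along the limiting orbit. Let $\ell\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{The spin}\label{s_spin}

At $r=0$ the equations \eqref{blowup} have the solution
\[
\xi=w=0,\qquad v=\frac{v_0p}{\sqrt{1+p^2}},\qquad \varpi=\frac{v_0}{\sqrt{1+p^2}},\qquad p'=\tfrac12v_0\sqrt{1+p^2}.
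\]
It is the parabolic Euler motion with its size forgotten, and $T=\log(1+p^2)$ along it. It runs from collision to ejection and crosses the section $\{r=0,\ v=0,\ \varpi>0\}$. Ignoring $c$, this section has coordinates $(\xi,w)$. The orbits which come from the collision restpoints, and those which go to the ejection restpoints, form analytic hypersurfaces $S_-$ and $S_+$ through its origin.

Let $z_\pm:S_\pm\to\C$ be the limits $z_\infty$ at the two ends, with $T=0$ on the section. They are real analytic. Indeed the nonlinear terms are $O(e^{-2T/5})$, so the limits converge uniformly on a complex neighborhood.

\begin{lemma}\label{l_spin}
Near the origin, $S_-$ and $S_+$ meet transversely in a two-dimensional disc $\cD$, and each of $z_-,z_+$ is a coordinate on $\cD$. Along the orbit of $d\in\cD$ the total change of $\theta$ is $2\pi-\Delta(d)$, where $\Delta$ is analytic and has a nondegenerate minimum $\Delta(0)=0$.
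\end{lemma}

\begin{proof}
Let $\cL=\partial_p(1+p^2)\partial_p$. The variational equations for the shape are
\begin{equation}\label{var}
\cL x=\kappa x+4y_p,\qquad \cL y=-2by-4x_p .
\end{equation}
The space $T_0S_\pm$ consists of the solutions which decay as $p\to\pm\infty$. The kernel of $dz_\pm$ is the line of solutions which decay like $|p|^{-1-\nu}$.

Let $F$ solve $\cL F=\kappa F$ with $F\sim|p|^{-1-\nu}$ at $-\infty$. As long as $F>0$, the function $(1+p^2)F_p$ increases. So $F$ is positive and increasing, and $F\sim Cp^\nu$ at $+\infty$ with $C>0$. Put
\begin{equation}\label{explicit}
\begin{aligned}
x&=-\tfrac12(3b+4)(b+3)F+(3+2b)pF_p+F_{pp},\\
y&=(1+b)F_p-pF_{pp}.
\end{aligned}
\end{equation}
This solves \eqref{var}, as one checks by substituting the identities
\begin{align*}
\cL F_p&=(\kappa-2)F_p-2pF_{pp},& \cL(pF_p)&=\kappa pF_p+2F_{pp},\\
\cL F_{pp}&=(\kappa-6)F_{pp}-4pF_{ppp},& \cL(pF_{pp})&=(\kappa+4)pF_{pp}+4F_{ppp}-2(\kappa-2)F_p .
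\end{align*}
It is $O(|p|^{-1-\nu})$ at $-\infty$. At $+\infty$,
\[
x\sim-\tfrac C{32}(\nu-1)(\nu-2)(3\nu^2-\nu-6)\,p^\nu ,
\]
and the coefficient is nonzero because $\nu>2$. So $\ker dz_-$ is not contained in $T_0S_+$. This proves transversality and shows that $z_-$ is a coordinate on $\cD$. The symmetry $(p,y)\mapsto(-p,-y)$ of \eqref{var} gives the same for $z_+$.

At $r=0$ we have $v'=\frac12(\varpi^2+\|w\|^2)$. Therefore $\chi=\arg(v+i\varpi)$ satisfies
\[
-2\chi'=\varpi+\frac{\varpi\|w\|^2}{v^2+\varpi^2}.
\]
Along the orbit of $d$ the angle $\chi$ falls from $\pi$ to $0$, so
\[
\Delta=\int\Bigl(\frac{\varpi\|w\|^2}{v^2+\varpi^2}+\frac{\im(\bar\xi w)}{1+|\xi|^2}\Bigr)d\tau .
\]
The integral converges exponentially, also for nearby complex initial values. So $\Delta$ is analytic. It has no linear part, and its quadratic part is
\[
\Delta_2=\int_{-\infty}^\infty\bigl(\tfrac12|\xi_p|^2+xy_p-yx_p\bigr)\,dp .
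\]
By \eqref{var} the integrand is $\frac14G_p$, where
\[
G=p\bigl[(1+p^2)|\xi_p|^2-\kappa x^2+2by^2\bigr]+(1+p^2)(xx_p+yy_p).
\]
Take a nonzero solution in $T_0\cD$. At both ends $(y,py_p)$ has exact order $|p|^{-1/2}$, while $(x,px_p)=o(|p|^{-1/2})$. Thus
\[
G=p\bigl[(py_p)^2+y\,(py_p)+2by^2\bigr]+o(1).
\]
The bracket is positive definite because $b>1/8$. So $G(+\infty)>0>G(-\infty)$, and $\Delta_2>0$.
\end{proof}

Take $\cD$ closed and small. Fix $\delta_0$ so that, for both triples and all $0<\delta<\delta_0$, the set $\{\Delta=\delta\}$ is a regular closed curve in the interior of $\cD$ which crosses each ray of the $z_+$-plane once, transversely.

Now let $Q$ be an Euler collision solution, with axis $e^{i\theta_*}$ and data $(h_*,t_*,Y_*)$. Fix a small $r_0$, and let $s_-$ be the value of $s$ when $Q$ crosses $r=r_0$ on its final approach. Fix also a small $s_+>0$.

\begin{lemma}\label{l_passage}
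For $d\in\cD$, small $\lambda>0$ and large $\ell$, put $\sigma=\lambda e^{-\ell}$. There is a collision-free solution segment, depending continuously on $(d,\lambda,\ell)$, which enters at size $r_0$, has $r=\sigma$ and $Y=Y_*$ at time $t_*$, and exits at size $\lambda$. As $\lambda\to0$ and $\ell\to\infty$ the following hold uniformly in $d$.
\begin{itemize}
\item[(a)] The entry point converges to that of $Q$, and there
\[
n=\Phi_-\bigl((r_0/\sigma)^\gamma z_-(d)\bigr)+o(\sigma^{1/4}).
\]
\item[(b)] The exit point converges to the point of $W$ with $\rho=0$, $s=s_+$ and $c_*=(\theta_*-\Delta(d),h_*,t_*,Y_*)$, and there
\[
n=\Phi_+\bigl(e^{\gamma\ell}z_+(d)\bigr)+o(e^{-\ell/4}).
\]
\end{itemize}
Here $\Phi_\pm$ are the maps $\Phi_{o'}$ at the two limit points. They do not depend on $d$.
\end{lemma}

\begin{proof}
Start with $v=0$, $\varpi>0$, $r=\sigma$ and $(h,t,Y)=(h_*,t_*,Y_*)$. Give $\theta$ the value for which the orbit of $d$ at $r=0$ has $\theta\to\theta_*$ in backward time. It remains to choose $(\xi,w)$.

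Near the restpoints, pull back a hypersurface $\{s=\text{const}\}$ by the flow for a long $T$-time, ending at a size at most $r_0$. By the inclination lemma the result is a graph over $(n,c)$ which is $C^1$ close to the stable manifold. Hence the $(\xi,w)$ whose forward orbits have $s=s_+$ at $r=\lambda$ contain a hypersurface which converges to $S_+$ in $C^1$. Similarly, those whose backward orbits have $s=s_-$ at $r=r_0$ contain a hypersurface which converges to $S_-$. By transversality these two hypersurfaces meet the normal plane to $\cD$ at $d$ in a unique common point near $d$. This point depends continuously on the parameters and tends to $d$.

The shape stays near the Euler shape, so there are no collisions. Lemma \ref{l_corner}, applied at each end, gives (a) and (b). Finally, $\Phi_+$ is independent of $d$ because at $\rho=0$ the equations for $(s,n)$ do not involve $c$.
\end{proof}

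\subsection{The flight of the binary}\label{s_flight}

Let $q=q_3-q_2$, and let $E_B$ and $L$ be the internal energy and angular momentum of the binary. Regard the binary as one point, and let $X=(X_1,X_B,X_4,\dots)$ and $V$ be the positions and velocities of the resulting $N-1$ points. Let $R$ be their least mutual distance.

Our binaries have eccentricity near one, and we observe them at their apocenters. There the state is described by $X$ and $I=(q,L,V)$. Let $P=P(I)$ be the Kepler period. For $I$ in a compact set and $R$ large, Levi-Civita regularization shows that the map from one apocenter to the next is analytic, of the form
\begin{equation}\label{map}
I\mapsto I+f_1(I,X),\qquad X\mapsto X+PV+f_2(I,X).
\end{equation}
The $f_i$ and their $I$-derivatives are $O(R^{-2})$, and their $X$-derivatives are $O(R^{-3})$. Indeed the perturbing forces obey these bounds and act for a bounded regularized time. For the same reason, omitting interactions at distances of order $k$ changes the $f_i$ by $O(k^{-2})$.

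A regularized solution of the isolated triple {\it escapes} if it exists for all future time, $E_B$ has a negative limit, and $V_B-V_1$ has a nonzero limit. On a collinear ejection solution, the $j$th apocenter is the one following the $j$th binary collision. We extend this numbering to nearby solutions by continuity, and write $(I^j,X^j)$ for the state there.

\begin{lemma}\label{l_flight}
{\rm(a)} Solutions of the isolated triple near a collinear escaping solution also escape. As functions of the initial state, $I^j\to I^\infty$ and $X^j/j\to P^\infty V^\infty$ in $C^1$. Moreover $I^j-I^\infty=O(1/j)$.

{\rm(b)} In the $N$-body problem, let the triple start within $O(1/k)$ of a state in a compact set of such escaping states, and let the other bodies have bounded velocities. Compare with the motion in which the triple starts at that state and is isolated, while the other bodies move freely. Suppose that in the comparison motion the other bodies stay at distance at least $k/C$ from each other and from the members of the triple, up to the $k$th apocenter. Then for $j\le k$ the two motions differ by $O(1/k)$ in $I^j$ and in $X^j/j$.
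\end{lemma}

\begin{proof}
Up to a fixed large apocenter $j_0$, use smooth dependence on initial conditions and parameters. After that, as long as $R\ge j/C$, the variable $I$ changes in total by $O(1/j_0)$. This in turn preserves the linear growth of $R$. So escape is an open condition and $I^j-I^\infty=O(1/j)$.

Let $(\delta I^j,\delta X^j)$ be the difference between the two motions in (b), and put $M_j=|\delta X^{j_0}|+\max_{j_0\le i\le j}|\delta I^i|$. From \eqref{map},
\[
|\delta X^j|\le Cj(M_j+k^{-2}),\qquad M_{j+1}\le(1+Cj^{-2})M_j+Ck^{-2}.
\]
Hence $M_k=O(1/k)$, which proves (b). The same inequalities without the terms $k^{-2}$ hold for derivatives with respect to the initial state of an isolated triple. So the derivatives of $I^j$ are bounded and have increments $O(j^{-2})$. This gives the $C^1$ convergence in (a).
\end{proof}

For an escaping solution define
\[
\Gamma=\lim_{j\to\infty}\bigl(\arg q-\arg(V_B-V_1),\ L\bigr),
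\]
the limit being taken over apocenters. This is a $C^1$ function of the initial state, and it vanishes on collinear solutions. We write $\Omega$ for the symplectic form.

\begin{lemma}\label{l_gamma}
Along a collinear escaping solution of the centered isolated triple, consider the Jacobi fields which are perpendicular to the line and have $\delta\omega=0$. Among them, $d\Gamma$ vanishes only on the infinitesimal rotations.
\end{lemma}

\begin{proof}
The perpendicular fields form a four-dimensional symplectic space. Since $\omega$ generates rotations, the null space of $\Omega$ on the subspace $\delta\omega=0$ consists of the rotations. By reflection symmetry, perpendicular fields change neither the radial variables nor the times of the apocenters. So, in polar Jacobi coordinates at the $j$th apocenter, the restriction of $\Omega$ to this subspace is $dL\wedge d(\arg q-\arg(X_B-X_1))$. Letting $j\to\infty$ shows that it is the pullback of an area form by $d\Gamma$. Thus $\ker d\Gamma$ lies in the null space.
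\end{proof}

For an escaping solution let $K$ be the limiting kinetic energy of the motion of the binary relative to the outer body.

\begin{lemma}\label{l_collinear}
Consider the collinear ejection solutions of the isolated triple.

{\rm(a)} Those with $h=0$ and $s>0$ escape.

{\rm(b)} Let $h<0$ and $K_0>0$. There is a compact interval $J$ of values of $s$, on a section $r=r_1$, such that the corresponding solutions of energy $h$ all escape and $K-K_0$ has opposite signs at the two ends of $J$. We may take $|K-K_0|$ as small as we like on $J$.
\end{lemma}

\begin{proof}
Put $Z=X_B-X_1$. This is a positive, concave function of time as long as body 1 has no collision.

(a) The solution projects to an orbit in the collision manifold with $v>v_0$. So $U\ge v^2/2>U_0$, and the shape never returns to the Euler shape. Thus $r_{12}$, $Z$ and $r$ are comparable and $r$ increases. The solution exists for all time, and $v\to\infty$ by McGehee's result. Now $\dot Z$ decreases to a nonnegative limit. If the limit were zero, then $\ddot Z\ge-C/Z^2$ would give $\dot Z^2\le2C/Z$, and so $r=O(t^{2/3})$. This contradicts $\frac d{dt}r^{3/2}=\frac32v\to\infty$. Hence $K>0$ and $E_B\to-K$.

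(b) The solutions with energy $h$ and $s\ge0$ are parametrized by $s_0=\lim_{r\to0}sr^{-\nu/2}\in[0,\infty)$. As $s_0\to\infty$ they converge, after magnification, to a solution in (a). So they escape for large $s_0$, and $K\to\infty$. The homothetic solution $s_0=0$ does not escape. Let $(\bar s,\infty)$ be the maximal interval of escape. By openness, the solution $\bar s$ does not escape.

On escaping solutions $Z$ increases, so it is nondecreasing on the solution $\bar s$. That solution therefore has no further triple collision. It has no collision of 1 with 2 either, since nearby collinear solutions would share it. So it exists for all time.

Suppose that $\dot Z$ had a positive limit on it. Since $h<0$, one fixed pair would eventually stay at bounded distance while the third body receded. This pair cannot be $12$, for then $\ddot r_{12}\le-1/C$ would force a collision. So it is $23$, and the solution escapes, a contradiction. Thus $\dot Z\to0$.

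Since $\lim\dot Z=\inf_t\dot Z$ is upper semicontinuous in $s_0$, we get $K\to0$ as $s_0\downarrow\bar s$. So the continuous function $K$ runs from $0$ to $\infty$ on $(\bar s,\infty)$. Choose a compact subinterval on which it crosses a small interval about $K_0$ without leaving it, and then take $r_1$ small.
\end{proof}

\subsection{Binary collisions}\label{s_binary}

Let $Q$ be an Euler collision solution. The regularized solutions near $Q$, followed until they reach $r=r_0$, form an analytic symplectic manifold. As coordinates we can use either the initial conditions or the values of $(n,s,c)$ at $r=r_0$. In this manifold the nearby Euler collision solutions form the submanifold $W=\{n=0\}$. Fixing the data defines a two-dimensional {\it fiber} in $W$, with coordinates $(\theta_*,s)$.

Consider a binary collision of $Q$. Let $f$ be the value of $L$ at the corresponding pericenter of a nearby solution. In Levi-Civita coordinates $f$ is analytic, $df\ne0$, and $\Sigma=\{f=0\}$ is the set of solutions which still have the collision.

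A solution in $\Sigma$ is determined by the time of the collision, the values of $E_B,X,V$ at that time, and the angle $\alpha$ of the line along which the pair collides. Changing only $\alpha$ will be called {\it turning} the collision. Restrict the form $\sum m_i\,d\dot q_i\wedge dq_i-dH\wedge dt$, where $H$ is the total energy, to the regularized collision states. The internal canonical form of the binary vanishes there, because the Levi-Civita position is zero. What remains does not involve $\alpha$. So $\partial_\alpha$ spans the symplectic orthogonal $(T\Sigma)^\Omega$.

We call the collision {\it clean} if $\partial_\alpha$ is not tangent to the fiber through $Q$. There are finitely many binary collisions, so admissibility is an open condition in $W$.

\begin{lemma}\label{l_clean}
Suppose that the collision is clean and that $f$ vanishes on $W$ near $Q$. Then $\partial_nf\circ\Phi_-:\C\to\R$ is nonzero at $Q$.
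\end{lemma}

\begin{proof}
Let $\cZ$ be the space of tangent vectors at $Q$ with $\delta n\in\Phi_-(\C)$. It has codimension two. We claim that $\cZ^\Omega$ is the tangent plane of the fiber.

Follow variations toward the triple collision, comparing solutions at equal values of $r$. For a vector in $\cZ$ we have $\delta n=O(r^{-1/4})$. By \eqref{local} all other components are then $O(r^{-1/4})$. Since $(h,t,Y)_T$ carries a factor $r^{3/2}$, the components $\delta(h,t,Y)$ are in fact bounded. For a vector tangent to the fiber, all components are bounded and $\delta(h,t,Y)\to0$.

On a section $r=\text{const}$ the symplectic form is
\[
\sqrt r\,\Omega_1+\Omega_2-dH\wedge dt .
\]
Here $\Omega_1$ is a smooth form in $(\theta,\xi,w,\varpi)$, $\Omega_2$ is a constant form in $Y$, and $H=h+H_2(Y)+O(r^2)$. The pairing of our two vectors is therefore $O(r^{1/4})+o(1)$. It is independent of $r$, so it is zero. The claim follows by counting dimensions.

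If $\partial_nf\circ\Phi_-=0$, then $\cZ\subset T\Sigma$. Hence $\partial_\alpha\in\cZ^\Omega$, and the collision is not clean.
\end{proof}

\subsection{Aiming at the next triple collision}\label{s_aim}

Let $Q$ be as in Theorem \ref{th2}, say with colliding triple $123$. Choose an inertial frame in which, at time $t_*$, the center of mass of the triple is at rest at the origin and body 4 is at the point $D>0$. Let $V_*$ be the velocity of body 4 at that time.

We are free to move $Q$ slightly within $W$ and to reflect it. So we may assume
\[
\im V_*\ne0,\qquad \theta_*=\delta\in(0,\delta_0).
\]
After a further small move, the number of binary collisions is locally minimal in $W$. Then each of them persists throughout a neighborhood in $W$, and Lemma \ref{l_clean} applies to it. The kernels of the functionals $\partial_nf\circ\Phi_-$ are finitely many lines in $\C$. We call them the {\it forbidden lines}.

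Let $k$ be a large integer. From the exit onward we use new units, in which lengths are multiplied by $k$, velocities by $k^{-1/2}$ and times by $k^{3/2}$. The binary will oscillate about $2k$ times on its way to body 4. We follow one family forward from the exit and another backward from a collision of $432$, each to its $k$th apocenter, and we match these {\it middle states}.

{\bf The forward family.}
Take the solutions of Lemma \ref{l_passage} with $\lambda=a/k$, and put
\[
\vartheta=\delta-\Delta(d),\qquad \zeta=k^{1/2}e^{\gamma\ell}z_+(d).
\]
We will keep $(a,\vartheta,\zeta)$ in a small fixed box, on which $\zeta$ and $z_+(d)$ are bounded away from zero.

In the new units the exit state converges to the state of size $a$, with $s=s_+$ and axis $e^{i\vartheta}$, on a zero energy collinear ejection solution. This solution escapes by Lemma \ref{l_collinear}(a). Its binary has limiting velocity $a^{-1/2}V_0e^{i\vartheta}$ and limiting period $a^{3/2}P_0$, for constants $V_0,P_0>0$. Put
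\[
a_0=\frac D{2P_0V_0}.
\]
For $(a,\vartheta)$ near $(a_0,0)$, the binary covers about half the distance to body 4 in $k$ periods. Body 1 moves the other way, and the remaining velocities tend to zero. By (A2), Lemma \ref{l_flight}(b) applies.

The exit state differs from a point of $W$ by $n=k^{-1/2}(\Phi_+(\zeta)+o(1))$. At that point of $W$ we have $\Gamma=O(1/k)$, by (F). Hence at the exit
\[
k^{1/2}\Gamma\to\Psi_a(\zeta),\qquad \Psi_a=d\Gamma\circ\Phi_+ .
\]
The map $\Psi_a$ is invertible. Indeed, by reflection symmetry $\Phi_+(\zeta)$ is a perpendicular variation. It has $\delta\varpi=0$, since otherwise $\delta\varpi$ would grow like $e^{-T/2}$ as $T\to-\infty$. For $\zeta\ne0$ it changes $(\xi,w)$, so it is not a rotation. Now apply Lemma \ref{l_gamma}.

At a middle state define
\[
\hat\Gamma=k^{1/2}\bigl(\arg q-\arg(V_B-V_4),\ L\bigr).
\]
In the forward family the center of mass of $123$ has velocity $o(k^{-1/2})$, and $V_4=k^{-1/2}(V_*+o(1))$. The errors in Lemma \ref{l_flight} are $O(1/k)$. Therefore
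\begin{equation}\label{bend}
\hat\Gamma\to\Psi_a(\zeta)+\bigl(a^{1/2}V_0^{-1}\im(V_*e^{-i\vartheta}),\ 0\bigr).
\end{equation}
At $(a,\vartheta)=(a_0,0)$ the right side has a unique zero $\zeta_0$. Since $\im V_*\ne0$, we have $\zeta_0\ne0$.

{\bf The choice of $k$.}
Parametrize the curve $\{\Delta=\delta\}$ by $d(\varphi)$, where $z_+(d(\varphi))=e^{g(\varphi)-i\varphi}$ and $g$ is real analytic and $2\pi$-periodic. If $k$ is allowed to be real, the equations $(a,\vartheta,\zeta)=(a_0,0,\zeta_0)$ are solved by $d=d(\varphi)$ and
\[
\ell(\varphi)=\frac{\varphi+\arg\zeta_0}\beta,\qquad
k(\varphi)=|\zeta_0|^2e^{\ell(\varphi)/2-2g(\varphi)},\qquad
\sigma(\varphi)=\frac{a_0e^{-\ell(\varphi)}}{k(\varphi)} .
\]
By Lemma \ref{l_passage}(a), the direction of the displacement at the entry is governed by
\[
A(\varphi)=\beta\log\bigl(r_0/\sigma(\varphi)\bigr)+\arg z_-(d(\varphi)).
\]
When $\varphi$ increases by $2\pi$, $k(\varphi)$ is multiplied by $e^{\pi/\beta}$ and $A$ increases by $3\pi\pm2\pi$. So both are nonconstant analytic functions, and $A$ is periodic modulo $\pi$. Choose $\varphi_0$ such that $k'(\varphi_0)\ne0$ and the line $\R e^{iA(\varphi_0)}$ is not forbidden.

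For large integers $m$ put $\varphi_m=\varphi_0+2\pi m$, and set
\[
k=\lfloor k(\varphi_m)\rfloor,\qquad \ell=\ell(\varphi_m)+\ell_1 .
\]
From now on all limits are taken along this sequence. As a function of $(d,\ell_1)$, the variable $\zeta$ is $\zeta_0e^{\gamma\ell_1}z_+(d)/z_+(d(\varphi_0))$ times a constant which tends to one. On $\{\vartheta=0\}$, the Jacobian of $\log\zeta$ with respect to $(\ell_1,\varphi)$ is $\frac14-\beta g'=\frac\beta2k'/k$. This is nonzero at $\varphi_0$. So $(\vartheta,\zeta)$ are coordinates near $(d(\varphi_0),0)$, uniformly in $m$. We may therefore let $(a,\vartheta,\zeta)$ range over a small fixed box about $(a_0,0,\zeta_0)$, as promised.

{\bf Matching.}
We describe a middle state by the coordinates $(\hat M,\hat\Gamma,\hat Y,\hat h,\hat\vartheta,\hat K)$, where
\begin{gather*}
\hat M=\frac{X_4-X_B}k-P\,(V_B-V_4),\qquad \hat\vartheta=\arg(V_B-V_4),\\
\hat K=\frac{m_Bm_4}{2(m_B+m_4)}|V_B-V_4|^2,\qquad \hat h=E_B+\hat K,
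\end{gather*}
and $\hat Y$ lists the pairs $(X/k+PV,\,V)$ for the center of mass of $432$ and for each of the remaining bodies. These coordinates determine the state.

On the forward family they converge uniformly, by Lemma \ref{l_flight}. The limit of $\hat\Gamma$ is \eqref{bend}, and
\begin{equation}\label{miss}
\hat M\to D\bigl(1-(a/a_0)e^{i\vartheta}\bigr).
\end{equation}
The limits of $(\hat Y,\hat h,\hat\vartheta,\hat K)$ are continuous functions of $(a,\vartheta)$. Call their values at $(a_0,0)$ $(Y_0,h_0,0,K_0)$. In $Y_0$ the triple $432$ is at $D$, body 1 is at $-m_BD/m_1$, and the spectators are where they were at time $t_*$. We have $K_0>0$. Also $h_0<0$, because in the limit
\[
-E_B=\tfrac12m_B|V_B|^2+\tfrac12m_1|V_1|^2>K_0 .
\]

Apply Lemma \ref{l_collinear}(b) to the triple $432$ and the values $h_0,K_0$, obtaining an interval $J$. The {\it backward family} consists of the solutions ending in an Euler collision of $432$ with $s\in J$, axis $-e^{i\vartheta'}$, energy $h'$ and outer data $Y'$. Here positions in $Y'$ are divided by $k$, and $(Y',h',\vartheta')$ ranges over a small box about $(Y_0,h_0,0)$. If $K$ is close enough to $K_0$ on $J$, then Lemma \ref{l_flight}(b) applies in reversed time. By (F) the comparison motion of the triple can be taken exactly collinear. So on this family, uniformly,
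\[
(\hat M,\hat\Gamma,\hat Y,\hat h,\hat\vartheta,\hat K)\to\bigl(0,\,0,\,Y',\,h',\,\vartheta',\,K(s,h')\bigr).
\]

Subtract the coordinates of the two middle states. We get a continuous map from a box of dimension $4N-1$ to $\R^{4N-1}$, and its limit is triangular. The component \eqref{miss} has the single nondegenerate zero $(a,\vartheta)=(a_0,0)$. Then \eqref{bend} has the single nondegenerate zero $\zeta_0$. The next components determine $(Y',h',\vartheta')=(Y_0,h_0,0)$. The last component is then $K_0-K(s,h_0)$, which has opposite signs at the ends of $J$.

So the limit map has no zero on the boundary of the box, and its Brouwer degree is $\pm1$. For large $k$ the two families therefore contain a common solution. Along these solutions all parameters except possibly $s$ converge to the values just listed, and $\hat K\to K_0$.

Continue this solution back from the entry to $t=0$, return to the original units, and call it $\tilde Q_k$. Its initial condition tends to that of $Q$. The flight lasts a time $O(k^{-1/2})$, so its collision time tends to $t_*$. Its range tends to $(1+m_B/m_1)D$. Its axis and the direction to its new target both tend to $-1$, and the line in (A2) tends to the real axis. This gives (a), (b), (A1) and (A2).

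To prove (c), take a binary collision of $Q$, with defining function $f$. Since $f$ vanishes on $W$, Lemma \ref{l_passage}(a) gives
\[
f(\tilde Q_k)=\partial_nf\circ\Phi_-\bigl((r_0/\sigma)^\gamma z_-(d)\bigr)+o(\sigma^{1/4}).
\]
The complex number in parentheses has modulus of exact order $\sigma^{1/4}$, and its argument tends to $A(\varphi_0)$ modulo $\pi$. That direction is not forbidden, so $f(\tilde Q_k)\ne0$ for large $k$. Thus $\tilde Q_k$ has no collision before its exit. At time $t_*$ it has $Y=Y_*$, so its diameter is at least $D$. This proves (c).

\subsection{The new binary collisions are clean}\label{s_clean}

The solution $\tilde Q_k$ may have binary collisions after its exit. All the properties obtained so far are open in the manifold $\tilde W$ of Euler collision solutions of $432$. So it suffices to show that, for large $k$, solutions satisfying (A3) accumulate at $\tilde Q_k$ in $\tilde W$.

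Suppose this fails for infinitely many $k$. Then a neighborhood of $\tilde Q_k$ in $\tilde W$ is covered by finitely many closed sets, on each of which a particular pericenter is a collision that is not clean. One of these sets has interior points arbitrarily near $\tilde Q_k$. Replace $\tilde Q_k$ by such a point, so near that the limits in Section \ref{s_aim} are unchanged. Near this point $\partial_\alpha$ is a vector field tangent to the fibers. Thus turning the collision through a sufficiently small angle gives a solution in the same fiber. We will continue the turning to an angle independent of $k$ and reach a contradiction. We work in the rescaled units.

Put $O=1$ if the collision precedes the middle state, and $O=4$ otherwise. Let $j\le k$ be its number, counted from the encounter with body $O$. Turn the collision through $\alpha$, follow the resulting solution to the middle apocenter, and call the state there $\mu_k(\alpha)$.

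We claim that, along a subsequence, there is $\alpha_0>0$ such that $\mu_k$ is defined and analytic on $[0,\alpha_0]$, and such that for any $\alpha_k\in[0,\alpha_0]$:
\begin{itemize}
\item[(i)] if $\alpha_k\to0$, then the values of $I$ at $\mu_k(\alpha_k)$ and $\mu_k(0)$ differ by $o(1)$;
\item[(ii)] if at $\mu_k(\alpha_k)$ both $L$ and the angle between $q$ and $V_B-V_O$ tend to zero, then $\alpha_k\to0$.
\end{itemize}

Suppose first that $j\to\infty$. By \eqref{map}, $I$ changes by $O(1/j)$ between the collision and the middle state. So, up to $o(1)$, the only effect of turning on $I$ is to rotate $q$ through $\alpha$. The claim follows, with $\alpha_0=1$.

Otherwise we may assume that $j$ is constant, and that the motion of the binary and body $O$ converges to a collinear escaping solution, with time reversed if $O=4$. By Lemma \ref{l_flight}, for small $\alpha_0$ the triple's part of $I$ at $\mu_k(\alpha)$ converges uniformly to $I^\infty$ of the turned three-body solution. The other velocities change by $o(1)$. This gives (i). Along the collinear solution, $\partial_\alpha$ is a perpendicular Jacobi field with $\delta\omega=0$. It is not a rotation, since it fixes $X_B-X_O$ at the collision. By Lemma \ref{l_gamma}, the turned solution has $\Gamma\ne0$ for $0<\alpha\le\alpha_0$, if $\alpha_0$ is small. This gives (ii).

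Now let $\mathcal S_k$ be the set of middle states of those members of the backward family which have the same $(h',Y')$ as $\tilde Q_k$. It is a compact embedded analytic surface with boundary, parametrized by $(\vartheta',s)$. It contains $\mu_k(\alpha)$ for small $\alpha$. Let $\alpha_k\in(0,\alpha_0]$ be maximal such that $\mu_k([0,\alpha_k])\subset\mathcal S_k$.

On $\mathcal S_k$, both $L$ and the angle between $q$ and $V_B-V_4$ tend to zero uniformly. If $O=4$, then (ii) gives $\alpha_k\to0$.

Suppose $O=1$. On $\mathcal S_k$ the velocity $V_1$ is within $o(1)$ of the value prescribed by $Y'$. Turning changes $V_4$ and the total momentum of $123$ at the middle state by $o(1)$. So $V_1$, $V_B$ and $V_4$ have the same limits at $\mu_k(\alpha_k)$ as at $\mu_k(0)$. In that limit $V_B-V_1$ and $V_B-V_4$ point in the same direction. Again (ii) gives $\alpha_k\to0$.

By (i), at $\mu_k(\alpha_k)$ we now have $\hat\vartheta\to0$ and $\hat K\to K_0$. Hence for large $k$ the parameter $\vartheta'$ is interior to its interval, and $s$ is not an endpoint of $J$. So $\mu_k(\alpha_k)$ is an interior point of $\mathcal S_k$. An analytic curve which runs inside an analytic surface cannot leave it at an interior point. By maximality $\alpha_k=\alpha_0$, which contradicts $\alpha_k\to0$.

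Thus an arbitrarily small move of $\tilde Q_k$ within $\tilde W$ achieves (A3). This completes the proof of Theorem \ref{th2}. QED

\section{Open Questions}

1. Can the energy and the angular momentum be prescribed? Our solutions accumulate at every admissible solution, but we have not held the integrals fixed. For $N=4$ the condition $\im V_*\ne0$ says that the angular momentum about the center of mass is nonzero. Zero angular momentum seems to need another argument.

2. Can any two of the bodies serve as the binary? We used \eqref{masses} only to get $b>1/8$ for both triples. Without spiraling, both the aiming and the removal of binary collisions break down.

3. Are the solutions of Mather and McGehee limits of noncollision singularities? This is one reading of a conjecture of Anosov, discussed in \cite{GHX}. Our solutions can be taken nearly collinear, but in \cite{MaMc} the shuttle is a single body rather than the binary.

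4. How large is the set of singular initial conditions? For four bodies it has measure zero \cite{Saari}. Our nested balls give no lower bound for its Hausdorff dimension.

\section{Acknowledgements}

Several ideas used here belong to others. The gluing of collision to ejection by a spin, and the use of Euler spiraling, come from \cite{Moeckel, MoMo}. Acceleration near triple collision and the nested sets go back to \cite{McGehee, MaMc} and were used in \cite{Xia}. The shuttling binary is taken from \cite{GHX}. The form of the solution \eqref{explicit} was suggested by Tschauner's splitting of the variational equations of the elliptic restricted problem \cite{Tschauner}.

\end{document}
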